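# Random cycles and a theorem of Tits type for birational maps in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a projective variety of dimension $d$. We prove that every group of birational transformations of $X$ either contains a non-abelian free group whose nontrivial elements have dynamical degree greater than one, or has a subgroup of index at most $d!$ in which the elements of dynamical degree one form a normal subgroup with abelian quotient. We also prove a strong law of large numbers for the dynamical degree of a random composition, a Berger–Wang formula for all dynamical degrees, and the absence of intermediate degree growth in finitely generated semigroups. The maps we need are obtained by closing random words into cycles.

## 1. Introduction

Let $X$ be an irreducible projective variety of dimension $d\ge2$ over an algebraically closed field of any characteristic. Fix a real ample class $L$ with $(L^d)=1$. For a dominant rational self-map $f$ put
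$$D_k(f)=((f^*L)^k\cdot L^{d-k}),\qquad \lambda_k(f)=\lim_n D_k(f^n)^{1/n},$$
where the intersection is computed on the graph of $f$. The dynamical degrees $\lambda_k\ge1$ are conjugacy invariants and are log-concave in $k$. If $f$ is birational, then $\lambda_k(f^{-1})=\lambda_{d-k}(f)$. Hence $\lambda_1(f)=1$ if and only if $\lambda_1(f^{-1})=1$.

### Previous results

*Groups.* The Tits alternative for the complex plane Cremona group is due to Cantat [C] and Urech [U]. In higher dimension, Zhang [Z], building on Dinh–Sibony [DS], proved a "theorem of Tits type" for groups of **automorphisms**; see [H1] for positive characteristic. Either the group contains a non-abelian free group, or, after passing to finite index, its elements with $\lambda_1=1$ form a normal subgroup with free abelian quotient of rank at most $d-1$. The proof uses the linear action on cohomology, which birational groups lack. For birational groups with $d\ge3$, I know of such alternatives only in special cases, such as hyperkähler manifolds [O] and tame automorphisms of affine 3-space [LP].

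*Random compositions.* Maher and Tiozzo [MT] proved a strong law for $\lambda_1$ along bounded non-elementary random walks on $\mathrm{Bir}(\mathbb P^2)$. They note that their method does not readily extend to dimension three. Aoun and Sert [AS] proved the analogous law for matrices, which covers monomial maps.

*Degree growth.* For a single map, Hu [H2] recently proved the sharp bound $D_k(f^n)=O(n^{2k(d-k)}\lambda_k(f)^n)$. For finitely generated groups, degree growth is described for $\mathrm{Bir}(\mathbb P^2)$ in [LPU], and the Berger–Wang formula there follows from hyperbolic geometry [BF].

### New results

**Theorem A.** *Every subgroup $\Gamma\subset\mathrm{Bir}(X)$ satisfies exactly one of the following.*

*(i) $\Gamma$ contains a free group of rank two in which every $g\neq\mathrm{id}$ has $\lambda_1(g)>1$.*

*(ii) There are a normal subgroup $\Gamma_0$ of index at most $d!$ and homomorphisms $\chi_1,\dots,\chi_d:\Gamma_0\to\mathbb R$ such that $\log\lambda_1=\max_i\chi_i$ on $\Gamma_0$.*

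*In case (ii), $Z=\{g\in\Gamma_0:\lambda_1(g)=1\}$ is a normal subgroup, and $\Gamma_0/Z$ embeds in $\mathbb R^{d-1}$.*

**Theorem B.** *Let $f_1,f_2,\dots$ be independent dominant rational self-maps of $X$ with a common finitely supported law. Put $w_n=f_n\circ\dots\circ f_1$, and let $\ell_k=\lim\frac1n\log D_k(w_n)$ be the constants given by Kingman's theorem.*

*(a) For every $\varepsilon>0$ there are $C,c>0$ such that*
$$\mathbb P\left(\left|\tfrac1n\log\lambda_1(w_n)-\ell_1\right|>\varepsilon\right)\le Ce^{-cn}.$$
*In particular $\frac1n\log\lambda_1(w_n)\to\ell_1$ almost surely.*

*(b) For every $k$, $\frac1n\log\lambda_k(w_n)\to\ell_k$ in probability.*

*(c) If the maps are birational and the law is symmetric, then $\ell_1>0$ if and only if the group generated by its support satisfies (i).*

For birational maps, (a) also applies to the inverses. So on threefolds the strong law holds for every dynamical degree.

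**Theorem C.** *Let $S$ be a finite nonempty set of dominant rational self-maps of $X$. Let $M_k(n)$ be the maximum of $D_k(w)$ over words $w$ of length $|w|=n$ in $S$, and put $\Lambda_k=\lim M_k(n)^{1/n}$. Then:*

*(a) $\Lambda_k=\sup_w\lambda_k(w)^{1/|w|}$ for every $k$;*

*(b) $M_1(n)=O(n^{8d^3}\Lambda_1^n)$.*

*Hence either some word in $S$ has $\lambda_1>1$, or the degrees of all words are bounded by a polynomial in their length.*

Theorems A and C reduce the Tits alternative in every dimension to groups whose finitely generated subgroups have polynomial degree growth. I do not settle that remaining case. I also do not prove Zhang's rank bound for $\Gamma_0/Z$, or almost sure convergence in B(b) for general $k$. The exponent $8d^3$ is not optimized.

### Method

The starting point is the idea of *random cycles* of Takahasi and Suzuki [TS]. One studies a random composition through the periodic repetition of its word, proves an exponential bound on average, and deduces a samplewise statement by Borel–Cantelli. Here $\lambda_k(w)$ is the growth rate of $D_k$ along $www\cdots$. If $w=ab$ is cut in half, then both junctions $ab$ and $ba$ of this cycle are ordinary random words. An avalanche principle passes from the junctions to the whole cycle.

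The only geometric input is the Khovanskii–Teissier inequality. Lemma 2.1 is a quantitative form of the link between Lorentzian polynomials and valuated matroids [BH, BHKL]. Inequalities between mixed degrees were applied to single maps by Xie [X], and the Ptolemy inequality by Hu and Jiang [HJ, H2]. Lemma 3.1 is modelled on the matrix avalanche principle [GS]. Sections 4 and 5 are counterparts of the theories of Furstenberg–Kifer [FK] and Guivarc'h–Raugi [GR]. The ergodic approach to the formula of Berger and Wang [BW] follows Morris [M].

## 2. An exchange inequality

A *Hodge cone* of dimension $d\ge1$ is a convex cone $V\ni0$ with a symmetric product $V^d\to[0,\infty)$, written $(x_1\cdots x_d)$. The product must be additive and homogeneous in each variable, not identically zero, and satisfy
$$(ab\,\Omega)^2\ge(aa\,\Omega)(bb\,\Omega).\tag{H}$$
The letters $\Omega,\Theta$ denote products with the appropriate number of factors. An element $h$ is *big* if $(h^d)>0$. Big elements exist: add up the factors of a positive product.

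Put $K=4^{d-1}$. The sign $\lesssim$ means inequality up to a constant depending only on $d$. When proving a non-strict inequality we may assume that all products are positive, by adding $\varepsilon h$ to every element and letting $\varepsilon\to0$.

Suppress $\Omega$ and apply (H) to $sa+s^{-1}b$ and $tc+t^{-1}e$. This gives
$$2\sqrt{(ab)(ce)}\le st(ac)+(st)^{-1}(be)+(s/t)(ae)+(t/s)(bc).$$
Minimizing over $s,t>0$ gives the Ptolemy inequality
$$\sqrt{(ab)(ce)}\le\sqrt{(ac)(be)}+\sqrt{(ae)(bc)}.\tag{1}$$

**Lemma 2.1.** *Let $\Omega$ have $d-r$ factors and let $\Theta$ have $r-1$ factors. Let $Y=y_1\cdots y_r$, and write $Y_i$ for $Y$ with $y_i$ omitted. Then for every $a\in V$,*
$$(\Omega\,a\,\Theta)(\Omega\,Y)\le4^{r-1}\max_i\,(\Omega\,y_i\,\Theta)(\Omega\,a\,Y_i).$$

*Proof.* The case $r=1$ is trivial. For $r\ge2$, suppress $\Omega$ and rescale $a$ and the $y_i$ so that $(a\Theta)=(y_i\Theta)=1$. Let $x$ be a factor of $\Theta$, and choose $j$ maximizing $(xY_j)$. The case $r-1$, with $\Omega x$ in place of $\Omega$, gives $i\ne j$ such that
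$$(xY_j)\le4^{r-2}(a\,x\,Y_{ij}),$$
where $Y_{ij}$ omits both $y_i$ and $y_j$. By (1) and the choice of $j$,
$$(Y)(a\,x\,Y_{ij})\le4\max\{(aY_j)(xY_i),\,(aY_i)(xY_j)\}\le4(xY_j)\max_l(aY_l).$$
Combining the two inequalities finishes the induction. ∎

Taking all $y_i=h$ gives a Siu inequality:
$$(\Omega\,a\,\Theta)(\Omega\,h^r)\le K(\Omega\,h\,\Theta)(\Omega\,a\,h^{r-1}).\tag{2}$$
Apply this with $\Omega=a^i$ for $0\le i<k$ and multiply the results. We get
$$(a^k\Theta)(h^d)\le K^k(a^kh^{d-k})(h^k\Theta).\tag{3}$$
By (2), a positive product stays positive when a factor is replaced by a big element. In particular, products of big elements are positive.

**Flats.** Take $d$ labelled copies of each element of $V$. By Lemma 2.1, the $d$-sets with positive product satisfy the basis exchange axiom, so they define a matroid of rank $d$.

For $A\subset V$, let $\operatorname{rk}A$ be the rank of the set of all copies of elements of $A$. It is the largest number of factors from $A$, with repetitions allowed, in a positive product. Put
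$$\operatorname{cl}A=\{x:\operatorname{rk}(A\cup\{x\})=\operatorname{rk}A\},$$
and call $A$ a *flat* if $A=\operatorname{cl}A$. As in any matroid, $\operatorname{cl}A$ is a flat of the same rank as $A$, and two distinct flats of rank $j$ meet in a flat of smaller rank.

If $e=\operatorname{rk}A<d$, then $x\in\operatorname{cl}A$ exactly when $(x\,a_1\cdots a_e\Theta)=0$ for all $a_i\in A$ and all $\Theta$. Hence flats are subcones.

A *similarity* is an additive homogeneous map between Hodge cones of the same dimension that multiplies all products by one positive constant. It preserves bigness. It also preserves ranks, because for any big $h$ we have $\operatorname{rk}A\ge e$ if and only if $(a_1\cdots a_eh^{d-e})>0$ for some $a_i\in A$. Consequently preimages of flats are flats.

## 3. Systems and the avalanche principle

Let $\Gamma$ be a monoid with a finite generating set $S$. Let $s_1,s_2,\dots$ be independent with a law $p$ of full support on $S$, and put $w_n=s_1\cdots s_n$.

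A *system* of dimension $d$ consists of:

- a finite set $\Xi$ of *states*, on which $\Gamma$ acts transitively on the right by permutations;
- Hodge cones $V_\xi$ of dimension $d$, and elements $L_\xi\in V_\xi$ with $(L_\xi^d)=1$;
- a left action of $\Gamma$ on $\bigsqcup_\xi V_\xi$ in which each $g$ restricts to similarities $V_{\xi g}\to V_\xi$.

**The geometric system.** Let $\Gamma$ be a monoid of dominant rational self-maps of $X$, with product $gh=h\circ g$. There is one state. The cone $V$ is the direct limit, under pullback, of the nef cones of all projective birational models over $X$. Condition (H) is the Khovanskii–Teissier inequality, valid in every characteristic [L, §1.6]. A map $g$ acts by pulling back to a model on which it becomes a morphism. This action is functorial, and it multiplies products by the degree of the corresponding extension of function fields.

In any system define
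$$D_k^\xi(g)=((gL_{\xi g})^kL_\xi^{d-k}),\qquad N=D_1,$$
$$\alpha_k(g,h)=\frac{D_k(gh)}{D_k(g)D_k(h)},\qquad \gamma_k(g)=\frac{D_{k-1}(g)D_{k+1}(g)}{D_k(g)^2}.$$
We usually omit states. In a formula about a product $gh\cdots$, the factor $g$ is evaluated at an arbitrary state $\xi$, the factor $h$ at $\xi g$, and so on.

By (H) and (3),
$$D_0=1,\qquad \log D_k\text{ is concave in }k,\qquad \alpha_d=1,\qquad\alpha_k\le K^k.\tag{4}$$
In particular $D_k\le N^k$. Inequality (2), with $a=gL$ and $h=gsL$, gives $N(g)D_d(s)\le KN(gs)D_{d-1}(s)$. So for some $c_0\in(0,1]$,
$$\alpha_1(g,s)\ge c_0\qquad(g\in\Gamma,\ s\in S).\tag{5}$$

With a uniformly distributed initial state $\xi$, the pairs $(\xi w_{n-1},s_n)$ form a stationary irreducible Markov chain. By Kingman's theorem there are constants $\ell_k$, concave in $k$, such that $\frac1n\log D_k(w_n)\to\ell_k$ almost surely and in $L^1$, from every state. If $\xi g=\xi$, put $r^\xi(g)=\lim_jN^\xi(g^j)^{1/j}$. In the geometric system $r(g)=\lambda_1(g)$. By subadditivity,
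$$n\ell_1\le\mathbb E\log(KN(w_n)),\qquad r^\xi(g)^n\le KN^\xi(g^n),\tag{6}$$
where the expectation includes the uniform initial state. By (2), changing the $L_\xi$ changes $N$ by a bounded factor, so it changes neither $\ell_1$ nor $r^\xi$.

An event depending on $n$ holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(e^{-cn})$ for some $c>0$. For every $\varepsilon>0$,
$$\log D_k(w_n)\le(\ell_k+\varepsilon)n\quad\text{w.o.p.}\tag{7}$$
To see this, cut $w_n$ into blocks $v$ of a large fixed length, and apply Hoeffding's inequality to the independent variables $\log(K^k\max_\xi D_k^\xi(v))$.

**Lemma 3.1 (avalanche principle).** *There is $\kappa=\kappa(d)\in(0,1)$ with the following property. Let $0<k<d$ and $\theta>0$. If $\alpha_k(g_i,g_{i+1})\ge\theta$ for $i<n$ and $\gamma_k(g_i)\le(\kappa\theta)^3$ for $i\le n$, then*
$$D_k(g_1\cdots g_n)\ge(\kappa\theta)^{n-1}\prod_iD_k(g_i).$$

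*Proof.* We first show that for all $x,y,z\in\Gamma$,
$$\alpha_k(x,y)\lesssim\alpha_k(x,yz)+\frac{\gamma_k(y)}{\alpha_k(y,z)^2}.\tag{8}$$
Put $A=L$, $B=xL$, $G=xyL$, $H=xyzL$ and $m=d-k$. For $0\le j\le k$ let
$$a_j=(A^mG^{k-j}H^j),\qquad b_j=(B^mG^{k-j}H^j),\qquad t_j=(G^{d-j}H^j)/(G^d).$$
Inequality (2) with $\Omega=H^j$ gives $b_{j+1}/t_{j+1}\le Kb_j/t_j$. Since $b_k/t_k=\alpha_k(y,z)b_0$, we obtain
$$b_j\gtrsim\alpha_k(y,z)\,b_0t_j.\tag{9}$$
For $j<k$, apply Lemma 2.1 with $\Omega=G^{k-j-1}H^j$, $a=G$, $\Theta=A^m$ and $Y=B^mH$:
$$a_jb_{j+1}\lesssim a_{j+1}b_j+(A^mB\,\Omega)(B^{m-1}GH\,\Omega).$$
By (3),
$$(A^mB\,\Omega)\lesssim\frac{(A^mB^k)}{(B^d)}(B^{m+1}\Omega)\lesssim\frac{D_k(x)}{(B^d)}\,t_j\,(B^{m+1}G^{k-1}),$$
$$(B^{m-1}GH\,\Omega)\lesssim t_{j+1}(B^{m-1}G^{k+1}).$$
Moreover $(B^{m+1}G^{k-1})(B^{m-1}G^{k+1})=\gamma_k(y)b_0^2$. Dividing by $b_jb_{j+1}$ and using (9), we get
$$\frac{a_j}{b_j}\lesssim\frac{a_{j+1}}{b_{j+1}}+\frac{D_k(x)}{(B^d)}\cdot\frac{\gamma_k(y)}{\alpha_k(y,z)^2}.$$
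Chain these $k$ inequalities. Since
$$\frac{a_0}{b_0}=\frac{D_k(x)}{(B^d)}\,\alpha_k(x,y),\qquad\frac{a_k}{b_k}=\frac{D_k(x)}{(B^d)}\,\alpha_k(x,yz),$$
this proves (8).

Let $K_1\ge1$ be the constant in (8), and put $\kappa=1/(2K_1)$. Then $\alpha_k(g_i,g_{i+1}\cdots g_n)\ge\kappa\theta$ for all $i<n$, by downward induction. This is clear for $i=n-1$, and at each further step (8) gives the lower bound $2\kappa\theta-(\kappa\theta)^3/(\kappa\theta)^2=\kappa\theta$. Multiplying over $i$ proves the lemma. ∎

## 4. Composition factors

Fix a nonprincipal ultrafilter on $\mathbb N$. The *ultrapower* of a system replaces $V_\xi$ by the cone of sequences $(x_j)$ in $V_\xi$ with $(x_jL^{d-1})$ bounded. Products are ultralimits, and $\Gamma$ acts termwise. By (2), these limits are finite and the action preserves boundedness. The ultrapower is a system with the same functions $D_k$.

In any system, $\Gamma$ acts on the set of all flats of rank $j$ by $g\cdot F=\operatorname{cl}(gF)$. Each $g$ acts injectively: if $g\cdot F=g\cdot F'$, then $F\cup F'$ has rank $j$, so $F=F'$.

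A system is *irreducible* if no flat of rank $0<j<d$ in its ultrapower has a finite orbit. Systems of dimension one are irreducible.

**Proposition 4.1.** *For every system of dimension $d$ there are irreducible systems $\mathcal V_1,\dots,\mathcal V_q$, with $q\le d$, whose state sets map equivariantly onto $\Xi$ and which have the following properties.*

*(a) There is $C$ such that $N_i^\eta\le CN^\xi$ whenever the state $\eta$ lies over $\xi$.*

*(b) $\ell_1=\max_i\ell_1(\mathcal V_i)$.*

*(c) For each $\xi$ there are states $\xi_i$ over $\xi$ such that $r^\xi(g)=\max_ir_i^{\xi_i}(g)$ for every $g$ fixing all states of all the $\mathcal V_i$.*

*Proof.* We use induction on $d$. It suffices to split a system that is not irreducible into two systems, of dimensions $e$ and $d-e$, satisfying (a)–(c).

Pass to the ultrapower and take a finite orbit of flats of rank $0<e<d$. Since $\Gamma$ acts injectively, it permutes this orbit transitively. Use the orbit as the new state set: $Fg$ is the flat sent to $F$ by $g$, and the cone attached to $F$ is the one containing it. This does not change the degrees.

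For each $F$ choose $z\in F$ with $(z^eL^{d-e})=1$. Define products on $F$ and on its ambient cone, respectively, by
$$(x_1\cdots x_e)'=(x_1\cdots x_eL^{d-e}),\qquad(y_1\cdots y_{d-e})''=(z^ey_1\cdots y_{d-e}).$$
Both satisfy (H). We claim that for $x_i\in F$,
$$(x_1\cdots x_e\,y_1\cdots y_{d-e})=(x_1\cdots x_e)'\,(y_1\cdots y_{d-e})''.\tag{10}$$
By continuity we may add $\varepsilon z$ to each $x_i$ and $\varepsilon L$ to each $y_j$, which makes the products being compared positive. If $a,b\in F$ and $\Omega$ contains $e-1$ factors from $F$, then $(ab\,\Omega)=0$. So (1) gives
$$(ac\,\Omega)(bc'\,\Omega)=(ac'\,\Omega)(bc\,\Omega)\quad\text{for all }c,c'.$$
Hence, when one $x_i$ is replaced by $z$, the left side of (10) changes by a factor that is unaffected by replacing the $y_j$, one at a time, by $L$. This proves (10).

By (10), each $g$ is a similarity for both new products. We obtain systems $\mathcal V'$ and $\mathcal V''$, with reference elements $z$ and $L$. Their first degrees are
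$$N'(g)=(gz\cdot z^{e-1}L^{d-e}),\qquad N''(g)=(gL\cdot z^eL^{d-e-1}).$$
By (2), both are at most $CN(g)$. This gives (a), and the inequalities $\ge$ in (b) and (c).

For the reverse inequalities, let $N_t$ be the first degree in the ambient system for the reference elements $z+tL$, normalized to volume one. Products with more than $e$ factors from $F$ vanish. So, as $t\to0$, we have $((z+tL)^d)\sim\binom de t^{d-e}$ at every state, and
$$N_t(g)\longrightarrow\tfrac ed\,N'(g)+\tfrac{d-e}d\,N''(g)\le\max\{N'(g),N''(g)\}.$$
Apply (6) to $N_t$, let $t\to0$ with $n$ fixed, and then let $n\to\infty$. This gives $\ell_1\le\max(\ell_1',\ell_1'')$ and $r\le\max(r',r'')$. ∎

## 5. Random walks in an irreducible system

In this section the system is irreducible and $S$ contains the identity. Put $p_0=\min_sp(s)$ and $\alpha=\alpha_1$.

**Lemma 5.1.** *In the ultrapower, $\mathbb P(w_nx\in H)\to0$ uniformly over elements $x$ of positive rank and flats $H$ of rank less than $d$.*

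*Proof.* Fix $0<j<d$. Let $\beta_j(n)$ be the supremum of $\mathbb P(w_n\cdot F=H)$ over flats $F,H$ of rank $j$. We first show that $\beta_j(n)\to0$.

Let $\nu_t$ be the law of $w_t\cdot F$, so that $\nu_{t+1}=\sum_sp(s)s_*\nu_t$. Each $s_*$ preserves the $\ell^2$ and $\ell^\infty$ norms. Since $S$ contains the identity, for every $s\in S$ we have
$$\|\nu_t\|_2^2-\|\nu_{t+1}\|_2^2=\tfrac12\sum_{u,v\in S}p(u)p(v)\|u_*\nu_t-v_*\nu_t\|_2^2\ge p_0^2\|s_*\nu_t-\nu_t\|_2^2.$$
So some $t<n$ satisfies $\|s_*\nu_t-\nu_t\|_\infty\le1/(p_0\sqrt n)$ for all $s$.

Choose a flat $G$ with $\nu_t(G)=\|\nu_t\|_\infty\ge\|\nu_n\|_\infty$. Its orbit is infinite, so for any integer $M$ the words of length less than $M$ send $G$ to at least $M$ distinct flats. Each has $\nu_t$-mass at least $\|\nu_n\|_\infty-M/(p_0\sqrt n)$. Hence $\beta_j(n)\le1/M+M/(p_0\sqrt n)$, and $\beta_j(n)\to0$.

Now let $q_j(n)$ be the supremum in the lemma, restricted to $\operatorname{rk}H\le j$. Then $q_0=0$. Suppose $q_{j-1}(n)\to0$, and let $H$ have rank $j$. Write $w_n=uv$ with $|u|=\lfloor n/2\rfloor$, and let $\nu$ be the law of $vx$. Fix $M$, and take $n$ so large that $q_{j-1}(|v|)\le M^{-2}$.

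Call a flat of rank at most $j$ *heavy* if its $\nu$-mass exceeds $2/M$. Heavy flats have rank $j$, and the intersection of two of them has mass at most $M^{-2}$. By inclusion–exclusion there are fewer than $M$ of them. If the preimage $F=u^{-1}H$ is heavy, then $u\cdot F=H$. Therefore
$$\mathbb P(w_nx\in H)=\mathbb E\,\nu(u^{-1}H)\le2/M+M\beta_j(\lfloor n/2\rfloor).$$
So $q_j(n)\to0$. ∎

**Lemma 5.2.** *For every $\eta>0$ and every sufficiently large $m$ there is $\delta>0$ such that*
$$\mathbb P\big(N(uw_mv)<\delta N(u)N(v)\big)\le\eta\qquad\text{for all }u,v\in\Gamma.$$

*Proof.* Take $m$ so large that the supremum in Lemma 5.1 is at most $\eta/|\Xi|$. Suppose that for every $j$ the assertion fails with $\delta=1/j$, for elements $u_j,v_j$ and an initial state $\xi_j$. After passing to a subsequence, the state $\xi=\xi_ju_j$ and the set $B$ of bad values of $w_m$ do not depend on $j$. We have $\mathbb P(w_m\in B)>\eta$.

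In the ultrapower, for each state $\zeta$ let $x_\zeta$ be the sequence $(v_jL/N^\zeta(v_j))_j$ in $V_\zeta$. It has positive rank, because $(x_\zeta L^{d-1})=1$. For a bounded sequence $y=(y_j)$ in $V_\xi$ define
$$\varphi(y)=\lim_j\frac{(u_jy_j\cdot L^{d-1})}{N(u_j)}.$$
Given such sequences $y^1,\dots,y^d$, apply Lemma 2.1 with $a=u_jL$, $\Theta=L^{d-1}$ and $Y=\prod_iu_jy^i_j$. In the limit,
$$(y^1\cdots y^d)\le K\max_i\ \varphi(y^i)\Big(L\prod_{l\ne i}y^l\Big).$$
So the zero set of $\varphi$ lies in a flat $H$ of rank less than $d$. For $g\in B$ we have $\varphi(gx_{\xi g})=0$. Hence
$$\mathbb P(w_m\in B)\le\sum_\zeta\mathbb P(w_mx_\zeta\in H)\le\eta,$$
a contradiction. ∎

**Lemma 5.3.** *There is $C_0$ such that $\mathbb E|\log\alpha(u,w_n)|\le C_0$ for all $u$ and $n$.*

*Proof.* Take $m$ as in Lemma 5.2 for $\eta=1/3$. If $n\ge m$, write $w_n=w_mv$, condition on $v$, and use $N(w_mv)\le CN(v)$. If $n<m$, use (5). In both cases we find $\delta\in(0,1]$, independent of $u$ and $n$, such that
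$$\mathbb P(\alpha(u,w_n)<\delta)\le1/3.\tag{11}$$
We turn this into a maximal inequality by Ottaviani's argument, using the identity
$$\alpha(u,vv')\,\alpha(v,v')=\alpha(u,v)\,\alpha(uv,v').\tag{12}$$

Let $\tau$ be the first $n$ with $\alpha(u,w_n)<\delta^2/K$. On $\{\tau\le n\}$ write $w_n=w_\tau v'$. By (11), $\alpha(w_\tau,v')\ge\delta$ with conditional probability at least $2/3$. In that case (12) and $\alpha\le K$ give $\alpha(u,w_n)<\delta$. Thus $\frac23\mathbb P(\tau\le n)\le\frac13$, and $\mathbb P(\tau<\infty)\le\frac12$.

By (5) and (12), $\alpha(u,w_n)\ge c_0\delta^2/K^2$ for all $n\le\tau$. If $\tau<\infty$, restart the argument with $uw_\tau$ in place of $u$, and continue in this way. By (12) and the strong Markov property,
$$\mathbb P\Big(\inf_n\alpha(u,w_n)<(c_0\delta^2/K^3)^j\Big)\le2^{-j}\qquad(j\ge1).$$
Together with $\alpha\le K$, this proves the lemma. ∎

Let $\rho\in\{1,\dots,d\}$ be the largest $k$ for which $D_k/N^k$ is bounded below by a positive constant on $\Gamma$, at all states. Thus $D_\rho$ and $N^\rho$ are comparable, and $\ell_\rho=\rho\ell_1$.

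**Proposition 5.4.** *(a) For every $\varepsilon>0$, $|\log N(w_n)-n\ell_1|\le\varepsilon n$ w.o.p.*

*(b) If $\rho<d$, then $\ell_{\rho+1}<(\rho+1)\ell_1$.*

*Proof.* (a) Choose $m$ such that $|\mathbb E\log N(w_m)-m\ell_1|+C_0\le\varepsilon m/2$ at every state. The increments $\log N(w_{(i+1)m})-\log N(w_{im})$ are bounded, by (4) and (5). By Lemma 5.3, their conditional means are within $\varepsilon m/2$ of $m\ell_1$. The Azuma–Hoeffding inequality gives (a).

(b) The function $Y=(\rho+1)\log N-\log D_{\rho+1}$ is nonnegative and unbounded. By (4),
$$Y(uv)\ge Y(u)+Y(v)+(\rho+1)\log(\alpha(u,v)/K).$$
Lemma 5.3 therefore gives a constant $C_1$ such that
$$\mathbb E\,Y(uw_n)\ge Y(u)+\mathbb E\,Y(w_n)-C_1.\tag{13}$$
Let $y_n=\mathbb E\,Y(w_n)$, with a uniform initial state. By (13), the sequence $y_n-C_1$ is superadditive. Since $y_n/n\to(\rho+1)\ell_1-\ell_{\rho+1}$, it suffices to find one $n$ with $y_n>C_1$.

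The chain on $\Xi$ is irreducible and aperiodic, with uniform stationary law. So for large $m$ all its $m$-step transition probabilities exceed $\eta=1/(2|\Xi|)$. Fix such an $m$ to which Lemma 5.2 applies. Then for all $u,v\in\Gamma$ and all states $\xi,\zeta$, some value $g$ of $w_m$ satisfies $\xi ug=\zeta$ and $N(ugv)\ge\delta N(u)N(v)$. For this $g$ we have
$$Y^\xi(ugv)\ge Y^\zeta(v)-C_2,$$
where $C_2$ does not depend on $u$ or $v$.

Choose $v$ and $\zeta$ with $Y^\zeta(v)\ge2C_1+C_2+1$. From any position, the walk then enters the set $\{Y\ge2C_1+1\}$ within $m+|v|$ steps with probability at least $p_0^{m+|v|}$. So its entrance time $\tau$ is almost surely finite. Applying (13) at time $\tau$ gives $y_n\ge(C_1+1)\mathbb P(\tau\le n)$, which exceeds $C_1$ for large $n$. ∎

## 6. Random cycles: proofs of Theorems A and B

**Lemma 6.1.** *Consider the geometric system, with the identity in $S$, and let $\varepsilon>0$. Take a list of at most eight random elements of $\Gamma$, each distributed as $w_n$ or $w_{n+1}$. Call a sequence $g_1,\dots,g_j$ of members of the list admissible if $g_i$ and $g_{i+1}$ are independent random variables for each $i$. Then w.o.p. all admissible sequences, of all lengths, satisfy*
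$$D_1(g_1\cdots g_j)\ge C^{-1}e^{jn(\ell_1-\varepsilon)},$$
*where $C$ does not depend on $j$ or $n$.*

*Proof.* By Proposition 4.1 there is an irreducible system with the same $\ell_1$ whose first degree $N$ is at most $C$ times the geometric one. We work in that system.

Let $\eta>0$. By Proposition 5.4(a), the following hold w.o.p. for all states, all members $a$ of the list, and all independent pairs $a,b$:
$$|\log D_\rho(a)-n\rho\ell_1|\le\eta n,\qquad\log D_\rho(ab)\ge2n\rho\ell_1-\eta n.$$
Hence $\alpha_\rho(a,b)\ge e^{-3\eta n}$.

Suppose $\rho<d$. Then $\gamma_\rho$ is bounded by a constant times $D_{\rho+1}/N^{\rho+1}$. By (7) and Proposition 5.4, $\gamma_\rho(a)\le e^{-\sigma n}$ w.o.p., for some $\sigma>0$ independent of $\eta$. If $9\eta<\sigma$ and $n$ is large, Lemma 3.1 gives
$$N(g_1\cdots g_j)^\rho\ge D_\rho(g_1\cdots g_j)\ge\kappa^je^{jn(\rho\ell_1-4\eta)}.$$
If $\rho=d$, the same bound holds because $D_d$ is multiplicative. Taking $\eta$ small finishes the proof. ∎

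**Proof of Theorem B(a).** First suppose that the identity has positive probability. Write $w_m=ab$ with $|a|=n=\lfloor m/2\rfloor$. Every initial segment of the cycle $a,b,a,b,\dots$ is admissible. By Lemma 6.1, $\log\lambda_1(w_m)\ge2n(\ell_1-\varepsilon)$ w.o.p. The upper bound follows from $\lambda_1\le KD_1$ and (7).

In general, consider the lazy law $\frac12(p+\delta_{\mathrm{id}})$, whose exponent is $\ell_1/2$. Exactly $n$ of its first $2n$ steps are drawn from $p$ with probability at least $1/(2n+1)$. So the probability of any set under the original walk at time $n$ is at most $2n+1$ times its probability under the lazy walk at time $2n$. The exponential bound transfers, and Borel–Cantelli gives almost sure convergence. ∎

Call $k$ a *break* if $0<k<d$ and $\sigma_k:=2\ell_k-\ell_{k-1}-\ell_{k+1}>0$. The function $k\mapsto\ell_k$ is affine between consecutive points of the set consisting of $0$, $d$ and the breaks. Since $\log\lambda_k$ is concave, a bound $\log\lambda_k(w)\ge(\ell_k-\varepsilon)|w|$ holds for all $k$ once it holds at these points.

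**Proof of Theorem B(b).** The upper bound follows from $\lambda_k\le K^kD_k$. For $k=0$ and $k=d$ we have $\lambda_k=D_k$. So let $k$ be a break, and write $w_m=ab$ as above.

Each of $a,b,ab,ba$ has the law of the walk at the corresponding time. By Kingman's theorem, with probability tending to one, $\alpha_k(a,b)$ and $\alpha_k(b,a)$ are at least $e^{-\varepsilon n}$, while $\gamma_k(a)$ and $\gamma_k(b)$ are at most $e^{-\sigma_kn/2}$. For $6\varepsilon<\sigma_k$ and large $n$, Lemma 3.1 applied to $a,b,a,b,\dots$ gives
$$\lambda_k(w_m)\ge\kappa^2e^{-2\varepsilon n}D_k(a)D_k(b).$$
As $\varepsilon$ is arbitrary, this is the required lower bound. ∎

**Proof of Theorems A and B(c).** The cases (i) and (ii) exclude each other. Indeed, a non-abelian free subgroup contains a nontrivial commutator of elements of $\Gamma_0$, and in case (ii) this commutator has $\lambda_1=1$.

Suppose first that $\Gamma$ is generated by the support of a finitely supported symmetric law. We may pass to the lazy law. Since $D_1\ge1$, we have $\ell_1\ge0$. We show that $\ell_1>0$ implies (i) and that $\ell_1=0$ implies (ii). This also proves B(c).

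*Step 1: the case $\ell_1>0$.* Let $a,b,c,e$ be independent copies of $w_n$. By symmetry, their inverses also have the law of $w_n$. Put $g=ab$ and $h=ce$. Every reduced word in $g^{\pm1},h^{\pm1}$ expands to an admissible sequence in $a^{\pm1},b^{\pm1},c^{\pm1},e^{\pm1}$.

Powers of cyclically reduced words are reduced. So by Lemma 6.1, w.o.p. every nontrivial cyclically reduced word in $g,h$ has $\lambda_1>1$. Every nontrivial reduced word is conjugate to one of these. Hence $g$ and $h$ freely generate a group as in (i).

*Step 2: the case $\ell_1=0$.* Take the factors $\mathcal V_i$ of Proposition 4.1, and let $d_i$ be their dimensions. The exponent $\ell_{d_i}(\mathcal V_i)$ is the average of $\log D^\xi_{d_i}(s)$. It vanishes, because the measure-preserving involution $(\xi,s)\mapsto(\xi s,s^{-1})$ changes the sign of this function. Also $\ell_1(\mathcal V_i)\le0$. By concavity, all exponents of $\mathcal V_i$ vanish.

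Proposition 5.4(b) now forces $\rho=d_i$ in $\mathcal V_i$. So $N_i$ is comparable to the multiplicative function $D_{d_i}^{1/d_i}$. Let $\Gamma'$ be the normal subgroup of finite index fixing all states. On $\Gamma'$, the functions $\psi_i=d_i^{-1}\log D_{d_i}^{\xi_i}$ are homomorphisms, and Proposition 4.1(c) gives
$$\log\lambda_1=\max_{i\le q}\psi_i\quad\text{on }\Gamma'.$$

Let $P$ be the convex hull of the $\psi_i$ in the finite-dimensional space $\mathrm{Hom}(\Gamma',\mathbb R)$. Its support function is determined by $\log\lambda_1$, which is invariant under conjugation. So $\Gamma$ permutes the vertices of $P$, of which there are at most $d$. Let $\Gamma_0\supset\Gamma'$ be the kernel of the resulting homomorphism $\pi:\Gamma\to\mathfrak S_d$.

Since $\Gamma_0/\Gamma'$ is finite, every $\Gamma_0$-invariant homomorphism $\Gamma'\to\mathbb R$ extends to $\Gamma_0$. Let $\chi_1,\dots,\chi_d$ be the extensions of the vertices, repeated if necessary. Every $g\in\Gamma_0$ has a positive power in $\Gamma'$, so $\log\lambda_1(g)=\max_i\chi_i(g)$. This is (ii).

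*Step 3: arbitrary groups.* Suppose that $\Gamma$ does not satisfy (i). Then each finitely generated subgroup $H$ has data $\pi_H$ and $\chi_{i,H}$ as in Step 2. Take an ultrafilter on the set of these subgroups that contains $\{H:g\in H\}$ for every $g\in\Gamma$. Put $\pi=\lim\pi_H$, $\Gamma_0=\ker\pi$ and $\chi_i=\lim\chi_{i,H}$. The last limit is finite, because
$$-\log\lambda_1(g^{-1})\le\chi_{i,H}(g)\le\log\lambda_1(g).$$
These data satisfy (ii).

*Step 4: the quotient.* Put $\chi=(\chi_1,\dots,\chi_d)$. Since $\lambda_1(g)=1$ implies $\lambda_1(g^{-1})=1$, we have $Z=\ker\chi$. The group $\chi(\Gamma_0)$ avoids the open negative orthant of $\mathbb R^d$. So does its rational span, and hence its real span. That span is therefore a proper subspace of $\mathbb R^d$. ∎

## 7. Proof of Theorem C

We work in the geometric system.

**Part (a).** The inequality $\ge$ is clear. For the converse we use the following theorem of Schreiber [S]. If $(\phi_n)$ is a subadditive sequence of continuous functions over a continuous map of a compact metric space, then
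$$\lim_n\tfrac1n\max\phi_n=\sup_{\nu\text{ ergodic}}\ \lim_n\tfrac1n\int\phi_n\,d\nu.$$
Apply it to $\phi_n=\log(K^kD_k(s_1\cdots s_n))$ over the shift on $S^{\mathbb N}$. Fix an ergodic measure $\nu$, and now let $\ell_j$ and $\sigma_j$ refer to its Kingman exponents. It suffices to find, for small $\varepsilon>0$, a word $w$ with
$$\log\lambda_j(w)\ge(\ell_j-3\varepsilon)|w|\quad\text{for all }j.$$
We may assume that $7\varepsilon<\sigma_j$ at every break.

Cut an initial segment of a $\nu$-random sequence as $yxy'$. Here $|y|=|y'|=m$, and $|x|$ is chosen independently and uniformly in $\{R,\dots,2R-1\}$, where $R\ge m$. Put $a_n=\int\log D_j(s_1\cdots s_n)\,d\nu$. The nonnegative variables $\log(K^j/\alpha_j(y,x))$ and $\log(K^j/\alpha_j(x,y'))$ both have mean
$$j\log K+a_m-\frac1R\sum_{n=R}^{2R-1}(a_{n+m}-a_n).$$
The sum telescopes, so as $R\to\infty$ this tends to $j\log K+a_m-m\ell_j$, which is $o(m)$.

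Fix a large $m$. By Markov's inequality and Kingman's theorem, for all large $R$ the following hold for all $j$ with probability at least $0.9$:
$$\alpha_j(y,x),\ \alpha_j(x,y')\ge e^{-\varepsilon m},\qquad\big|\log D_j(v)-\ell_j|v|\big|\le\varepsilon|v|\quad(v=y,x,y').\tag{14}$$

Let $E\subset S^m\times S^m$ be the set of pairs $(y,y')$ for which some word $x$ of length at least $m$ satisfies (14). By ergodicity, as $R\to\infty$ the law of $(y,y')$ tends to $\nu_m\otimes\nu_m$, where $\nu_m$ is the law of $y$. So $E$ has measure greater than $1/2$ for this symmetric measure. Hence $E$ contains some pair $(y,y')$ together with $(y',y)$.

Let $x,x'$ be the corresponding words, and form the cycle $w=yxy'x'$. At a break $j$, each of its four pieces has
$$\gamma_j\le e^{-(\sigma_j-4\varepsilon)m}\le(\kappa e^{-\varepsilon m})^3.$$
Lemma 3.1, applied to the powers of $w$, gives
$$\log\lambda_j(w)\ge(\ell_j-\varepsilon)|w|-4\varepsilon m+4\log\kappa\ge(\ell_j-3\varepsilon)|w|.$$
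For $j=0$ and $j=d$ this bound follows directly from (14). Concavity gives it for all $j$. ∎

**Part (b).** Put $a(n)=\log M_1(n)-n\log\Lambda_1$, so that $a(n)=o(n)$. Put
$$b=\frac{4d^2\log2}{d+1}>2\log K.$$
Fix $m\ge1$. For $0\le i\le d$, let $t_i=(i+1)b/m$, and let $n_i\ge0$ maximize $a(n)-t_in$. We claim that some $n_i$ is less than $dm$.

Suppose not. Take a word of length $n_i$ and degree $M_1(n_i)$, and write it as $u_iv_i$ with $|v_i|=im$. By the choice of $n_i$,
$$\log N(u_iv_j)\le\log N(u_iv_i)+(j-i)m(t_i+\log\Lambda_1).\tag{15}$$
Let $c_i=\big(\prod_{j\ne i}v_jL\big)>0$. Apply Lemma 2.1 to the element $u_iv_iL$, with $\Theta=L^{d-1}$ and $Y=\prod_{j\ne i}u_iv_jL$. It gives an index $\tau(i)\ne i$ with
$$c_i\,N(u_iv_i)\le K\,c_{\tau(i)}\,N(u_iv_{\tau(i)}).$$
The map $\tau$ has a periodic orbit $I$. Take logarithms, use (15), and sum over $I$. The terms involving $c_i$ and $\Lambda_1$ cancel, leaving
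$$0\le|I|\log K+b\sum_{i\in I}(i+1)(\tau(i)-i)=|I|\log K-\frac b2\sum_{i\in I}(\tau(i)-i)^2<0.$$
This contradiction proves the claim.

Let $A(n)=\max_{j\le n}a(j)$. If $n_i<dm$, then $a(n)\le A(dm)+t_dn$ for all $n$. Hence
$$A(2dm)\le A(dm)+8d^3\log2\qquad\text{for every }m\ge1.$$
Iterating over powers of two gives $A(n)\le8d^3\log n+O(1)$. ∎

## References

[AS] R. Aoun, C. Sert, *Law of large numbers for the spectral radius of random matrix products*, Amer. J. Math. 143 (2021).

[BF] E. Breuillard, K. Fujiwara, *On the joint spectral radius for isometries of non-positively curved spaces and uniform growth*, Ann. Inst. Fourier 71 (2021).

[BH] P. Brändén, J. Huh, *Lorentzian polynomials*, Ann. of Math. 192 (2020).

[BHKL] M. Baker, J. Huh, M. Kummer, O. Lorscheid, *Lorentzian polynomials and matroids over triangular hyperfields 1, 2*, arXiv:2508.02907, arXiv:2607.15375.

[BW] M. Berger, Y. Wang, *Bounded semigroups of matrices*, Linear Algebra Appl. 166 (1992).

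[C] S. Cantat, *Sur les groupes de transformations birationnelles des surfaces*, Ann. of Math. 174 (2011).

[DS] T.-C. Dinh, N. Sibony, *Groupes commutatifs d'automorphismes d'une variété kählérienne compacte*, Duke Math. J. 123 (2004).

[FK] H. Furstenberg, Y. Kifer, *Random matrix products and measures on projective spaces*, Israel J. Math. 46 (1983).

[GR] Y. Guivarc'h, A. Raugi, *Frontière de Furstenberg, propriétés de contraction et théorèmes de convergence*, Z. Wahrsch. Verw. Gebiete 69 (1985).

[GS] M. Goldstein, W. Schlag, *Hölder continuity of the integrated density of states for quasi-periodic Schrödinger equations and averages of shifts of subharmonic functions*, Ann. of Math. 154 (2001).

[H1] F. Hu, *A theorem of Tits type for automorphism groups of projective varieties in arbitrary characteristic*, Math. Ann. 377 (2020).

[H2] F. Hu, *Degree growth of rational and meromorphic self-maps*, arXiv:2610.18094.

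[HJ] F. Hu, C. Jiang, *Uniform Turán estimates and sharp bounds for degree and mixed orbit growth*, arXiv:2609.29877.

[L] R. Lazarsfeld, *Positivity in Algebraic Geometry I*, Springer, 2004.

[LP] S. Lamy, P. Przytycki, *Tits alternative for the 3-dimensional tame automorphism group*, arXiv preprint, 2022.

[LPU] A. Lonjou, P. Przytycki, C. Urech, *Finitely generated subgroups of algebraic elements of plane Cremona groups are bounded*, arXiv:2307.01334.

[M] I. Morris, *The generalised Berger–Wang formula and the spectral radius of linear cocycles*, J. Funct. Anal. 262 (2012).

[MT] J. Maher, G. Tiozzo, *Random walks, WPD actions, and the Cremona group*, arXiv:1807.10230.

[O] K. Oguiso, *Tits alternative in hyperkähler manifolds*, Math. Res. Lett. 13 (2006).

[S] S. Schreiber, *On growth rates of subadditive functions for semiflows*, J. Differential Equations 148 (1998).

[TS] H. Takahasi, S. Suzuki, *Distribution of cycles for one-dimensional random dynamical systems*, arXiv:2108.05522.

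[U] C. Urech, *Subgroups of elliptic elements of the Cremona group*, J. Reine Angew. Math. 770 (2021).

[X] J. Xie, *Algebraic dynamics and recursive inequalities*, arXiv:2402.12678.

[Z] D.-Q. Zhang, *A theorem of Tits type for compact Kähler manifolds*, Invent. Math. 176 (2009).
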